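\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mgoth}{\mathfrak{m}}
\newcommand{\ngoth}{\mathfrak{n}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\renewcommand{\labelenumi}{\rm(\alph{enumi})}

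\begin{document}

\title[Sandwiched hypersurface singularities]{Sandwiched hypersurface singularities\\ and fibrations by rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A singularity is called {\it sandwiched\/} if it occurs on a variety that has a birational morphism to a smooth variety.
We determine the sandwiched isolated hypersurface singularities in every dimension $n\ge2$, over every field of characteristic zero:
they are exactly those with an equation $uv=g(z_1,\dots,z_{n-1})$.
In particular, no blow-up of a smooth threefold has a terminal point of type $cD$ or $cE$.
We also show that an isolated hypersurface singularity on a variety fibered by rational curves has multiplicity at most $3$, whatever the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bk$ be a field of characteristic zero.
By a {\it singularity\/} we mean a pair $(Y,y)$, where $Y$ is a variety of dimension $n\ge2$ and $y\in Y(\bk)$ is a singular point.
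Two singularities are {\it isomorphic\/} if their complete local rings are isomorphic $\bk$-algebras.
A singularity is {\it sandwiched\/} if it is isomorphic to some $(Y,y)$ for which there is a birational morphism from $Y$ to a smooth variety.
These are the singularities that one can create by blowing up an ideal on a smooth variety.

Normal sandwiched surface singularities are well understood.
Spivakovsky \cite{Spi} characterized them by their resolution graphs, de Jong and van Straten \cite{dJvS} described their deformations,
and Fantini, Favre and Ruggiero \cite{FFR} characterized them by their links.
They are rational, so the complex hypersurfaces among them are Du Val singularities, and the graph criterion retains type $A$ and excludes types $D$ and $E$.

That criterion rests on the factorization of birational morphisms of smooth surfaces into point blow-ups, which has no counterpart when $n\ge3$.
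The classical obstruction in higher dimension is Abhyankar's theorem \cite{Abh} that exceptional divisors over a smooth variety are birationally ruled.
It excludes no terminal point of a complex threefold, because all exceptional divisors over such a point are ruled.
To our knowledge, the following question has remained unanswered in every dimension $n\ge3$:
{\it which isolated hypersurface singularities are sandwiched?}

One family is easy to find:
\begin{quote}
A singularity is {\it of type $cA$\/} if its complete local ring has the form $\bk[[u,v,z_1,\dots,z_{n-1}]]/(uv-g(z_1,\dots,z_{n-1}))$.
\end{quote}
If $g$ is a nonzero polynomial, then forgetting $v$ maps the hypersurface $uv=g$ birationally to $\aff^n$.
We prove that there are no other examples.

\begin{theorem} \label{A}
For an isolated hypersurface singularity $(Y,y)$ of any dimension $n\ge2$, the following are equivalent:
\begin{enumerate}
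\item $(Y,y)$ is sandwiched;
\item $(Y,y)$ is of type $cA$.
\end{enumerate}
\end{theorem}

When $\bk$ is algebraically closed, (b) says that the quadratic part of an equation has rank at least $2$.
No assumption is made on the dimension of the fibers of the birational morphism.

A variety with a birational morphism to $\aff^n$ is fibered by the preimages of parallel lines, and this fibration is what the proof uses.
So we also obtain:

\begin{theorem} \label{B}
Let $(Y,y)$ be an isolated hypersurface singularity of dimension $n\ge2$.
Suppose that $Y\to Z$ is a dominant morphism of varieties whose geometric generic fiber is an integral rational curve.
\begin{enumerate}
\item The multiplicity of $Y$ at $y$ is at most $3$.
\item If $n\ge4$ and $\bk(Y)$ is purely transcendental over $\bk(Z)$, then $(Y,y)$ is of type $cA$.
\end{enumerate}
\end{theorem}

Theorems \ref{A} and \ref{B} are proved in paragraphs \ref{proofA} and \ref{proofB}.
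The bound $3$ is attained for every $n\ge3$ (Example \ref{sharp}), and neither theorem holds for non-isolated singularities (Example \ref{noniso}).
For isolated complete intersection singularities we obtain a necessary condition (Corollary \ref{ci}), but not a classification.
Section \ref{secapp} contains applications to terminal threefolds and to birational extensions of polynomial rings, such as cluster algebras.

The main work is done in Section \ref{secmain}, and the idea is as follows.
Exactly one curve of the fibration passes through a general point, so the curves through $y$ should be counted by a zero-cycle of degree $1$.
If $(Y,y)$ is not of type $cA$, then after a field extension it deforms to a quadric cone without points of odd degree.
The tangent directions at the vertex of a curve of odd degree would give such a point.

Two difficulties have to be overcome.
First, a deformation of the germ need not extend to a compactification of $Y$.
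We therefore deform the equations of the space of stable maps instead, after making that space affine by Jouanolou's device \cite{Jou}.
Second, stable maps have automorphisms, and a count with denominators is useless for a parity argument.
The idea that curves can be counted by integers is due to Fukaya and Ono \cite{FO}, and was developed in symplectic geometry by Parker \cite{Par} and by Bai and Xu \cite{BX}.
We use an elementary algebraic substitute, obtained by blowing up the coarse moduli space.

\subsection*{Conventions}
A {\it variety\/} is an integral separated scheme of finite type over $\bk$.
Birational morphisms are not required to be proper.
Chow groups $A_i(-)$ and zero-cycles have integer coefficients.
If $G$ is a form, $V_+(G)$ is the projective hypersurface that it defines.
We often denote a sheaf or a section and its pullbacks by the same symbol.

\section{Preliminaries}

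The first lemma is a variant of the presentation lemmas of Lindel, Ojanguren and Gabber (see \cite{CHK}).

\begin{lemma} \label{affine}
Every sandwiched singularity of dimension $n$ is isomorphic to some $(Y',y')$ such that $Y'$ has a birational morphism to $\aff^n$.
\end{lemma}

\begin{proof}
Let $Y\to X$ be birational with $X$ smooth, and let $x$ be the image of $y$.
We may assume that $X=\Spec A$ and $Y=\Spec A[a_1/a,\dots,a_l/a]$, where $a,a_i\in A$, $a\neq0$ and $a(x)=0$.
Embed $X$ in an affine space with $x$ at the origin.
Since $V(a)$ has dimension $n-1$, a general linear projection $\psi:X\to\aff^n$ is finite, is \'etale at $x$, and satisfies $\psi^{-1}(0)\cap V(a)=\{x\}$.

Let $R=\Oo_{\aff^n,0}$ and $R'=\Oo_{X,x}$, so that $\hat R=\hat R'$.
Then $R'/aR'$ is a finite $R$-module, and $R\to R'/aR'$ is surjective by Nakayama's lemma.
Its kernel $J$ satisfies $J\hat R=a\hat R$, so $J=a'R$ for some $a'$ with $a'R'=aR'$.
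Write each $a_i/a$ with denominator $a'$, and choose $a_i'\in R$ congruent to the new numerator modulo $a'R'$.
As $R'$ is flat over $R$,
$$
R'[a_1/a,\dots,a_l/a]=R'\otimes_R R[a_1'/a',\dots,a_l'/a'].
$$
Hence $\Oo_{Y,y}$ is essentially \'etale over a local ring of $R[a_1'/a',\dots,a_l'/a']$.
Both have residue field $\bk$, so they have the same completion.
\end{proof}

\begin{lemma} \label{compact}
Let $(Y,y)$ be an isolated singularity and $\phi:Y\to Z$ a morphism to a projective variety.
Some neighborhood of $y$ is an open subset of a projective variety $\bar Y$ such that $\bar Y\setminus\{y\}$ is smooth and $\phi$ extends to $\bar Y$.
\end{lemma}

\begin{proof}
Take a projective closure of an affine neighborhood of $y$ that is smooth outside $y$, and replace it by the closure of the graph of $\phi$.
The singular points other than $y$ form a closed set disjoint from that neighborhood.
By Hironaka's theorem they can be resolved by blow-ups with centers lying over this set.
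\end{proof}

\begin{definition}
Let $r$ be a prime number. A form of degree $r$ over a field $K$ is {\it $r$-anisotropic\/} if it has no nontrivial zero over any finite extension of $K$ of degree prime to $r$.
The zero form in no variables is $r$-anisotropic.
By Springer's theorem \cite[Cor.\ 18.5]{EKM}, every anisotropic quadratic form is $2$-anisotropic.
\end{definition}

\begin{lemma} \label{aniso}
Let $K\supseteq\bk$ be a field and $\tau$ an indeterminate.
If $G(X_1,\dots,X_j)$ is $r$-anisotropic over $K$, then $G+\tau X_{j+1}^r$ is $r$-anisotropic over $K(\tau)$.
\end{lemma}

\begin{proof}
Let $L/K(\tau)$ have degree prime to $r$.
Some place of $L$ over $\tau=0$ has ramification index and residue degree prime to $r$; let $v$ be its normalized valuation.
For $0\neq a\in L^j$ we have $v(G(a))=r\min_i v(a_i)$, because $G$ has no nontrivial zero over the residue field.
For $0\ne b\in L$, the integer $v(\tau b^r)$ is prime to $r$.
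So $G(a)+\tau b^r=0$ forces $a=0$ and $b=0$.
\end{proof}

\begin{para} \label{stacks}
Let $\cl S$ be a separated Deligne--Mumford stack of finite type over $\bk$, with coarse moduli space $\rho:\cl S\to S$.
Then $\rho$ is a proper homeomorphism, $\rho_*\Oo_{\cl S}=\Oo_S$, and $\rho_*$ is exact on quasi-coherent sheaves and preserves coherence.
The formation of $S$ and of $\rho_*$ commutes with flat base change (see \cite[\S\S2.2--2.3]{AV}).
Consequently, if $S$ is affine and $\cl F$ is a vector bundle on $\cl S$ or on a closed substack, then $\Hom(\cl F,-)$ is exact on quasi-coherent sheaves.
\end{para}

\begin{para} \label{chow}
We need three facts about schemes of finite type over a field.
\begin{enumerate}
\item A section of a vector bundle of rank $d$ on a scheme of pure dimension $d+j$, with zero scheme $D$, has a {\it localized top Chern class\/} in $A_j(D)$.
This class is $[D]$ if the section is regular, and it is compatible with Gysin restriction to effective Cartier divisors \cite[Prop.\ 14.1]{Ful}.
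Gysin maps commute with flat pullback and proper pushforward \cite[Thm.\ 6.2]{Ful}.
\item If $X$ is proper over a smooth connected curve $T$ over an algebraically closed field and $\alpha\in A_1(X)$,
then the degree of the Gysin restriction of $\alpha$ to $X_t$ is independent of the closed point $t$ \cite[Prop.\ 10.2]{Ful}.
\item If $X'\to X$ is a torsor under a vector bundle of rank $b$, then pullback $A_j(X)\to A_{j+b}(X')$ is bijective \cite[Thm.\ 52.13]{EKM}.
\end{enumerate}
\end{para}

\section{Rational curves through a singular point}
\label{secmain}

Let $X_0,\dots,X_N$ be coordinates on $\proj^N$, let $x_i=X_i/X_0$ be the coordinates on $\aff^N=\{X_0\ne0\}$, and let $y$ be the origin of $\aff^N$.
Write $\mgoth\subset\Oo_{\proj^N}$ for the ideal sheaf of $y$.
This section is devoted to the following statement.

\begin{theorem} \label{main}
Let $Y\subset\proj^N$ be a closed subvariety of dimension $n\ge2$ containing $y$, with ideal sheaf $\cl I$.
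Assume that $Y$ is smooth outside $y$ and is a local complete intersection at $y$.
Let $r\ge2$, and suppose that we are given:
\begin{itemize}
\item[(i)] a surjective morphism $\phi:Y\to Z$ to a projective variety, whose geometric generic fiber is isomorphic to $\proj^1$ and has degree $m$ in $\proj^N$;
\item[(ii)] a polynomial $f\in(x_1,\dots,x_N)^r$ that vanishes on $Y\cap\aff^N$ and does not belong to $\mgoth_y\cl I_y$;
\item[(iii)] a form $G_\eps\in\bk[\eps][X_1,\dots,X_N]$ of degree $r$ in the $X_i$ such that $G_0(x_1,\dots,x_N)$ is the homogeneous part of degree $r$ of $f$ {\rm(}which may be zero\/{\rm)};
\item[(iv)] a projective $\bk$-scheme $Q$ such that $V_+(G_\eps)\subseteq\proj^{N-1}_{\bk(\eps)}$ is isomorphic to $Q_{\bk(\eps)}$.
\end{itemize}
Then $Q$ has a zero-cycle of degree $m$.
\end{theorem}

The hypotheses remain in force until the proof is completed in \ref{proofmain}.
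Note that $Y$ is normal and has a rational point, so it is geometrically integral.
Let $U=Y\cap\aff^N$, and let $\cl N$ be the dual of the vector bundle $\cl I/\cl I^2$ on $Y$.

\begin{notation} \label{W}
Let $\cl W$ be the stack of stable maps $\gamma:(C,\sigma)\to\proj^N$ of genus $0$ and degree $m$, with one marked point $\sigma$, such that $\gamma(\sigma)=y$.
By translation, $\cl W\times\aff^N$ is an open substack of $\overline{\cl M}_{0,1}(\proj^N,m)$.
So, by \cite{Kon,FP}, $\cl W$ is a smooth, proper, irreducible Deligne--Mumford stack of dimension
$$
d=(N+1)m-2 .
$$
Its coarse space $W$ is a projective variety, and $\rho:\cl W\to W$ is an isomorphism over the dense open set $W^\circ$ of maps without automorphisms.

A nodal curve $C$ of genus $0$ satisfies $H^1(\Oo_C(-\sigma))=0$. Hence:
\begin{equation} \label{van}
H^1(\cl A(-\sigma))=0\quad\text{for every globally generated coherent sheaf $\cl A$ on $C$.}
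\end{equation}
For $j\ge0$, the spaces $H^0(\gamma^*\Oo(j)(-\sigma))$ are therefore the fibers of a vector bundle $\cl G_j$ on $\cl W$, whose formation commutes with base change.

Let $P$ be the space of forms of degree $r$ in $X_1,\dots,X_N$.
Fix $e>\max(r,\deg f)$ so large that $\cl I(e)$ and
$\cl R=\ker\big(\Oo(e-r)\otimes P\to\Oo(e)\big)$
are globally generated on $\proj^N$.
Multiplication defines a coherent sheaf
$$
\cl T=\coker\big(\cl G_{e-r}\otimes P\to\cl G_e\big)
$$
on $\cl W$. It need not be locally free.
\end{notation}

\begin{lemma} \label{branch}
Let $L\supseteq\bk$ be a field, let $w\in W(L)$, and let $\gamma:(C,\sigma)\to\proj^N$ be the corresponding stable map over $\bar L$.
Let $G\in P\otimes L$.
If $\gamma^*(X_0^{e-r}G)$ has image zero in the fiber of $\cl T$ at $\gamma$, then $V_+(G)\subseteq\proj^{N-1}_L$ has a zero-cycle of degree $m$.
\end{lemma}

\begin{proof}
We first define pointed subcurves $(C_i,c_i)$ of $C$.
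If the component containing $\sigma$ is not contracted by $\gamma$, there is only one, namely $(C,\sigma)$.
Otherwise, let $C'$ be the largest connected union of contracted components that contains $\sigma$.
The $C_i$ are then the connected components of the closure of $C\setminus C'$, and $c_i$ is the unique point of $C_i\cap C'$.
In both cases $\gamma(c_i)=y$, the map $\gamma|_{C_i}$ is not constant near $c_i$, and the degrees $m_i$ of the $\gamma|_{C_i}$ add up to $m$.

In a local parameter $t$ of $C_i$ at $c_i$, write
$$
\gamma^*(x_1,\dots,x_N)=a_it^{j_i}+\cdots,\qquad 0\ne a_i\in\bar L^N,\quad j_i\ge1 .
$$
By hypothesis $\gamma^*(X_0^{e-r}G)=\sum_k b_k\gamma^*(P_k)$, where $P_k\in P$ and the $b_k$ are sections of $\gamma^*\Oo(e-r)$ vanishing at $\sigma$.
They vanish at every $c_i$, since in the second case they are constant on $C'$.
Comparing coefficients of $t^{rj_i}$ gives $G(a_i)=0$.

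So $\sum_i m_i[a_i]$ is a zero-cycle of degree $m$ on $V_+(G)_{\bar L}$.
It depends only on the isomorphism class of $\gamma$, which is Galois invariant because $w\in W(L)$.
Hence the cycle is defined over $L$.
\end{proof}

\begin{para} \label{equations}
We now write equations for the stable maps that lie on $Y$, as in \cite{Kon}. Choose an exact sequence
\begin{equation} \label{pres}
\Oo(-e')^{l'}\longrightarrow\Oo(-e)^{l}\xrightarrow{(F_1,\dots,F_l)}\cl I\longrightarrow0
\end{equation}
on $\proj^N$ with $e'\ge e$ and $F_1=X_0^ef$.
For $p\in U$, let $\gamma_p$ be the composite of $\gamma$ with the translation $X_i\mapsto X_i+p_iX_0$ ($i\ge1$).
Then $\gamma_p(\sigma)=p$, $\gamma_y=\gamma$, and $\gamma_p^*\Oo(1)=\gamma^*\Oo(1)$.
On $\cl W\times U$ we have:
\begin{itemize}
\item the vector bundle $\cl F=\cl G_e^{\,l}$ and its section $\Phi=(\gamma_p^*F_1,\dots,\gamma_p^*F_l)$;
\item the homomorphism $\Psi:\cl F\to\cl G_{e'}^{\,l'}$ given by the pullback under $\gamma_p$ of the relations in \eqref{pres}, which satisfies $\Psi\Phi=0$;
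\item the surjection $\lambda:\cl F\to\cl T$ that takes the class of the first coordinate, where from now on $\cl T$ is viewed as a sheaf supported on $\cl W\times\{y\}$.
\end{itemize}
The zero locus of $\Phi$ parametrizes the pairs $(\gamma,p)$ for which $\gamma_p$ factors through $Y$.
Let $\cl M$ be the part of it, with reduced structure, where $\phi\circ\gamma_p$ is constant and $\deg\gamma_p^*\omega_Y=-2$.
Both conditions concern degrees of line bundles, so $\cl M$ is open and closed in the reduced zero locus.
Let $M\subseteq W\times U$ be its image, a reduced closed subscheme.
\end{para}

\begin{lemma} \label{kernel}
Let $(\gamma,p)$ be a geometric point of $\cl M$, and let $E$ be the kernel of the linear map induced by $\Psi$ on the fibers at that point.
\begin{enumerate}
\item $E=H^0(\gamma_p^*\cl N(-\sigma))$ and $\dim E=d$.
\item If $p=y$, then $\lambda$ maps $E$ onto the fiber of $\cl T$.
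\end{enumerate}
\end{lemma}

\begin{proof}
(a) Pulling \eqref{pres} back to $C$ and dualizing gives the first equality.
The cokernel of $T_{\proj^N}|_Y\to\cl N$ is supported at $y$, hence globally generated.
So $\gamma_p^*\cl N$ is an extension of two globally generated sheaves, and $H^1(\gamma_p^*\cl N(-\sigma))=0$ by \eqref{van}.
Since $\det\cl N=\omega_Y(N+1)$, Riemann--Roch gives $\dim E=\deg\gamma_p^*\cl N=d$.

(b) Let $\cl H=\gamma_*\Oo_C(-\sigma)$.
This is an $\Oo_Y$-module with support of dimension $1$, and $H^1(\cl H)\subseteq H^1(\Oo_C(-\sigma))=0$. We claim:
\begin{equation} \label{star}
\begin{minipage}[t]{.85\textwidth}
\it if $\cl A$ and $\cl B$ are coherent sheaves on $\proj^N$, $\cl A$ is generated by its global sections outside $y$,
and some map $\cl A\otimes\cl H\to\cl B$ is surjective outside $y$, then $H^1(\cl B)=0$.
\end{minipage}
\end{equation}
Indeed, some map $\cl H^{\oplus j}\to\cl B$ has cokernel supported at $y$.
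Its image has vanishing $H^1$, because its kernel has vanishing $H^2$.

Consider the skyscraper sheaf $\bar{\cl H}=\cl H(e)/\mgoth^r\cl H(e)$.
By \eqref{star} with $\cl A=\cl R$, the kernel of the surjection $\cl H(e-r)\otimes P\to\mgoth^r\cl H(e)$ has vanishing $H^1$.
So this map is surjective on global sections.
The fiber of $\cl G_j$ is $H^0(\cl H(j))$, and it follows that the fiber of $\cl T$ injects into $H^0(\bar{\cl H})$.
It is now enough to show that $E=H^0(\cl N\otimes\cl H)$ maps onto $H^0(\bar{\cl H})$.

Evaluation on $F_1$ gives a map $\cl N\to\Oo_Y(e)$.
It is surjective at $y$, because $f$ is part of a basis of $\cl I_y/\cl I_y^2$.
So $\cl N\otimes\cl H\to\bar{\cl H}$ is surjective; let $\cl B$ be its kernel.
A vector field vanishing at $y$ sends $f$ into $\mgoth^r$, so the natural map $\mgoth T_{\proj^N}\otimes\cl H\to\cl N\otimes\cl H$ lands in $\cl B$.
That map is surjective outside $y$, where $Y$ is smooth.
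Moreover, $\mgoth T_{\proj^N}$ is generated by global sections outside $y$, since the stabilizer of $y$ in $\mathrm{PGL}_{N+1}$ is transitive on $\proj^N\setminus\{y\}$.
So $H^1(\cl B)=0$ by \eqref{star}, which proves (b).
\end{proof}

\begin{notation}
By \cite[Lemme 1.5]{Jou}, there is an affine variety $W'$ that is a torsor under a vector bundle on $W$.
Let $b$ be the rank of that bundle, and let $M'\subseteq W'\times U$ be the preimage of $M$.
\end{notation}

The next result cuts out the preimage of $\cl M$ by exactly $d$ equations, without losing the information carried by $\lambda$.

\begin{proposition} \label{projector}
There exist an affine scheme $S$, an \'etale morphism $S\to W'\times U$ that is an isomorphism over $M'$,
and an idempotent endomorphism $\Pi$ of $\cl F$ of rank $d$ on $\cl S=\cl W\times_WS$, such that:
\begin{enumerate}
\item $\lambda\circ\Pi=\lambda$;
\item $\Pi\Phi$ and $\Phi$ define the same closed substack of $\cl S$, and its image in $S$ is the set $M'$.
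\end{enumerate}
\end{proposition}

\begin{proof}
Begin with $S=W'\times U$, and let $\cl M'\subseteq\cl S$ be the preimage of $\cl M$.
Every open neighborhood of the closed set $M'$ in an affine scheme contains an affine one.
So we may shrink $S$ around $M'$ whenever necessary and still apply \ref{stacks}.

By Lemma \ref{kernel}(a), $\Psi$ has constant rank on the reduced stack $\cl M'$, and its kernel there is a subbundle $\cl E_0$ of rank $d$.
By \ref{stacks}, there is a projector of $\cl F|_{\cl M'}$ onto $\cl E_0$, and it lifts to an endomorphism $\theta$ of $\cl F$ on $\cl S$.
The characteristic polynomial $\chi\in\Oo(S)[t]$ of $\theta$ restricts to $t^{\rk\cl F-d}(t-1)^d$ on $M'$.
A factorization into comaximal monic polynomials lifts after an affine \'etale base change that is an isomorphism over $M'$ \cite[More on Algebra, \S Lifting]{Sta}.
So we may assume that $\chi=\chi_0\chi_1$, with comaximal monic factors lifting $t^{\rk\cl F-d}$ and $(t-1)^d$ respectively.
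Then $\cl F=\cl E\oplus\cl K$, where $\cl E=\ker\chi_1(\theta)$ and $\cl K=\ker\chi_0(\theta)$.
The bundle $\cl E$ has rank $d$ and restricts to $\cl E_0$.

By Lemma \ref{kernel}(b) and Nakayama's lemma, $\lambda|_{\cl E}$ is surjective along $\cl M'$; after shrinking $S$, it is surjective everywhere.
By \ref{stacks}, there is $\mu:\cl K\to\cl E$ with $\lambda\circ\mu=\lambda|_{\cl K}$.
Replace $\cl K$ by $(1-\mu)(\cl K)$.
Then we still have $\cl F=\cl E\oplus\cl K$, and now $\lambda(\cl K)=0$.
The projector $\Pi$ onto $\cl E$ with kernel $\cl K$ satisfies (a).

The map $\Psi|_{\cl K}$ is injective on the fibers along $\cl M'$.
Shrink $S$ so that it is injective on all fibers, and so that $\Phi$ has no zeros outside $\cl M'$.
On the closed substack $\Pi\Phi=0$, the section $\Phi$ lies in $\cl K$ and is killed by $\Psi$, so it is zero. This proves (b).
\end{proof}

\begin{para} \label{blowup}
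We next pass from stacks to schemes.
The coherent sheaf $\rho_*(\cl G_e^{\,l})$ on $W$ is locally free over $W^\circ$.
Let $\tilde W$ be the closure of $W^\circ$ in the Grassmannian of its locally free quotients of rank $\rk\cl F$.
Then $\tilde W$ is a projective variety and $\tilde W\to W$ is an isomorphism over $W^\circ$.
The universal quotient $\tilde{\cl F}$ is the pullback of $\rho_*(\cl G_e^{\,l})$ modulo the subsheaf of sections that vanish over $W^\circ$.

Let $\tilde S=\tilde W\times_WS$. It is smooth of relative dimension $b$ over $\tilde W\times U$, hence flat over $\tilde W$.
So the description of $\tilde{\cl F}$ remains valid on $\tilde S$ and on $\tilde S\times\aff^1$.
It follows that every section, endomorphism or linear form $\xi$ of $\cl F$ on $\cl S\times\aff^1$ induces a section, endomorphism or linear form $\tilde\xi$ of $\tilde{\cl F}$ on $\tilde S\times\aff^1$.
This operation respects composition and changes nothing over $W^\circ$.
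In particular $\tilde\Pi$ is idempotent, and its image $\tilde{\cl E}$ is a vector bundle of rank $d$.

Let $\eps$ be the coordinate of $\aff^1$. Define sections of $\cl F$ on $\cl S\times\aff^1$ by
$$
\Theta=\big(\gamma^*(X_0^{e-r}(G_\eps-G_0)),0,\dots,0\big)\qquad\text{and}\qquad s=\Pi(\Phi+\Theta).
$$
Then $\tilde s$ is a section of $\tilde{\cl E}$. We claim:
\begin{equation} \label{zeros}
\begin{minipage}[t]{.85\textwidth}
\it if $\tilde s$ vanishes at a point lying over $z\in S\times\aff^1$, then $s$ vanishes at the point of $\cl S\times\aff^1$ lying over $z$.
\end{minipage}
\end{equation}
Suppose that $s$ does not vanish there.
Then some function $a$ on the affine scheme $S\times\aff^1$ satisfies $a(z)\neq0$ and lies in the ideal sheaf of the zero locus of $s$.
By \ref{stacks}, $a=\xi(s)$ for some linear form $\xi$ on $\cl F$.
So $\tilde\xi(\tilde s)=a$, and $\tilde s$ has no zero over $z$. This proves \eqref{zeros}.
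\end{para}

\begin{notation} \label{alpha}
Let $\tilde M\subseteq\tilde W\times U$ and $\tilde M'\subseteq\tilde S$ be the preimages of $M$.
Then $\tilde M$ is projective over $U$, and $\tilde M'\to\tilde M$ is a torsor under a vector bundle of rank $b$.
By \eqref{zeros} and Proposition \ref{projector}(b), all zeros of $\tilde s|_{\eps=0}$ lie in $\tilde M'$.

Let $T\to U$ be a morphism, where $T$ is a point or a smooth connected curve over $\bk$ or $\bar\bk$; subscripts denote base change.
The scheme $\tilde S_T$ has pure dimension $d+b+\dim T$.
By \ref{chow}(a) and (c), the localized top Chern class of $\tilde s|_{\eps=0}$ on $\tilde S_T$ defines a class
$$
\alpha_T\in A_{b+\dim T}(\tilde M'_T)\cong A_{\dim T}(\tilde M_T).
$$
\end{notation}

\begin{lemma} \label{one}
The class $\alpha_y\in A_0(\tilde M_y)$ has degree $1$.
\end{lemma}

\begin{proof}
The degree can be computed over $\bar\bk$.
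Any two points of $U(\bar\bk)$ lie in the image of a smooth connected curve.
So $\deg\alpha_p$ is independent of $p\in U(\bar\bk)$, by \ref{chow}(a) and (b).

Take $p$ general. Then $\phi$ is smooth along the fiber $C_p\cong\proj^1$ through $p$, and $y\notin C_p$.
The curve $C_p$ has degree $m$ and trivial normal bundle in $Y$, so $\deg\omega_Y|_{C_p}=-2$.
If $(\gamma,p)\in\cl M$, then $\gamma_p$ has image $C_p$ and degree $m$.
So it maps one component isomorphically onto $C_p$ and contracts the others.
With only one marked point, stability leaves no room for contracted components.
Thus $\cl M$ has exactly one point over $p$, and that point lies over $W^\circ$.

The tangent space at this point to the zero scheme of $\Phi$ in $\cl W\times\{p\}$ is $H^0(\cl N_{C_p/Y}(-p))=0$.
By Proposition \ref{projector}(b), the zero scheme of $\tilde s|_{\eps=0}$ on $\tilde S_p$ is therefore one reduced fiber $\aff^b$ of $W'\to W$.
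It has codimension $d$ and lies in the smooth locus of $\tilde S_p$, so the section is regular.
Hence $\alpha_p$ is the class of a point.
\end{proof}

\begin{para} \label{proofmain}
{\bf Proof of Theorem \ref{main}.}
Let $D\subseteq\tilde S_y\times\aff^1$ be the zero scheme of $\tilde s$, and represent its localized top Chern class by a cycle $\sum_jn_j[V_j]$,
where the $V_j\subseteq D$ are varieties of dimension $b+1$.
Write $i^!$ for Gysin restriction to $\eps=0$. By \ref{chow}(a),
\begin{equation} \label{sum}
\alpha_y=\sum_jn_j\,i^![V_j]\qquad\text{in }A_b(\tilde M'_y).
\end{equation}
The divisor $\eps=0$ is principal, so $i^![V_j]=0$ unless $V_j$ dominates $\aff^1$. We discard the terms that do not.

Let $V$ be one of the remaining $V_j$, and let $L=\bk(V)\supseteq\bk(\eps)$.
The generic point of $V$ gives a point of $W(L)$, and hence a stable map $\gamma$ over $\bar L$.
By \eqref{zeros}, $s$ vanishes at the corresponding point of $\cl S\times\aff^1$, which lies over $y\in U$.
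So $\lambda(\Phi+\Theta)=\lambda(s)=0$ in the fiber of $\cl T$ at $\gamma$, by Proposition \ref{projector}(a).
The first coordinate of $\Phi+\Theta$ at this point is
$$
\gamma^*(F_1-X_0^{e-r}G_0)+\gamma^*(X_0^{e-r}G_\eps).
$$
The form $F_1-X_0^{e-r}G_0$ belongs to $(X_1,\dots,X_N)^{r+1}$, so the first summand comes from $\cl G_{e-r}\otimes P$.
Hence the second summand has image zero in the fiber of $\cl T$.
By Lemma \ref{branch} and (iv), $Q_L$ has a zero-cycle of degree $m$.
Its closure is a cycle of dimension $b+1$ on $V\times Q$ whose pushforward to $V$ is $m[V]$.

Apply $i^!$ to these cycles and take the combination with coefficients $n_j$.
By \eqref{sum}, we obtain a class in
$$
A_b(\tilde M'_y\times Q)\cong A_0(\tilde M_y\times Q)
$$
whose pushforward to $\tilde M_y$ is $m\alpha_y$.
By Lemma \ref{one}, this class has degree $m$.
Since $\tilde M_y$ is projective, we can push it forward to $Q$. \hfill\qedsymbol
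\end{para}

\section{Equations of the singular point}

Let $(Y,y)$ be a complete intersection singularity.
Write $\hat\Oo_{Y,y}=\bk[[z_1,\dots,z_c]]/J$ with $J\subseteq\ngoth^2$, where $\ngoth=(z_1,\dots,z_c)$.
By an {\it equation\/} of $(Y,y)$ we mean an element of $J\setminus\ngoth J$.

\begin{proposition} \label{order}
Let $(Y,y)$ be a complete intersection singularity such that $Y$ is projective and smooth outside $y$.
Let $\phi:Y\to Z$ be a surjective morphism to a projective variety, with geometric generic fiber $\proj^1$.
Let $h$ be an equation of $(Y,y)$.
\begin{enumerate}
\item $h\notin\ngoth^4$.
\item If some line bundle on $Y$ has odd degree on the generic fiber of $\phi$, then the quadratic part of $h$ has a hyperbolic plane as an orthogonal summand.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that one of the assertions fails. Put $r=3$ if it is (a), and $r=2$ if it is (b).
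Then $h\in\ngoth^r$ and, after a linear change of the $z_i$, the part of degree $r$ of $h$ is an $r$-anisotropic form $q(z_1,\dots,z_j)$ for some $j\ge0$.
Indeed, in case (a) we take $j=0$, and in case (b) the nondegenerate part of the quadratic form is anisotropic.

Some line bundle on $Y$ has degree prime to $r$ on the generic fiber; in case (a), $\omega_Y$ is one.
Multiplying it by the $r$-th power of a sufficiently ample bundle, we get an embedding $Y\subset\proj^N$ in which the generic fiber has degree $m$ prime to $r$.
Choose coordinates so that $y$ is the origin and $x_i\equiv z_i$ modulo the square of the maximal ideal of $\hat\Oo_{Y,y}$, for $1\le i\le c$.

Let $I\subset\bk[x_1,\dots,x_N]$ be the ideal of $Y\cap\aff^N$, and let $\hat I=I\,\bk[[x]]$.
Lift $\bk[[x]]\to\hat\Oo_{Y,y}$ to a surjection $\eta:\bk[[x]]\to\bk[[z]]$; then $\hat I=\eta^{-1}(J)$.
Since $h-\eta(q(x_1,\dots,x_j))\in\ngoth^{r+1}$, the series $h$ has a preimage $\hat f\in\hat I$ congruent to $q(x_1,\dots,x_j)$ modulo $(x)^{r+1}$.
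We have $\hat f\notin(x)\hat I$, because $h\notin\ngoth J$.
Choose $f\in I$ congruent to $\hat f$ modulo $(x)^{r+1}\hat I$. Then $f$ satisfies condition (ii) of Theorem \ref{main}, and its part of degree $r$ is $q$.

Let $K=\bk(\tau_{j+1},\dots,\tau_N)$, where the $\tau_i$ are indeterminates, and put
$$
G_\eps=q(X_1,\dots,X_j)+\sum_{i=j+1}^N\tau_i(\eps X_i)^r,\qquad Q=V_+(G_1)\subset\proj_K^{N-1}.
$$
Rescaling $X_{j+1},\dots,X_N$ shows that $V_+(G_\eps)\cong Q_{K(\eps)}$.
So Theorem \ref{main}, applied to $Y_K$ over $K$, gives a zero-cycle of degree $m$ on $Q$.
But $G_1$ is $r$-anisotropic by Lemma \ref{aniso}, so $r$ divides the degree of every closed point of $Q$. This is a contradiction.
\end{proof}

\begin{corollary} \label{ci}
If an isolated complete intersection singularity is sandwiched, then the quadratic part of each of its equations has a hyperbolic plane as an orthogonal summand.
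\end{corollary}

\begin{proof}
The hypotheses and the conclusion depend only on the complete local ring.
By Lemmas \ref{affine} and \ref{compact}, we may assume that $Y$ is projective, is smooth outside $y$, and has a birational morphism to $\proj^{n-1}\times\proj^1$.
The generic fiber of $Y\to\proj^{n-1}$ is a regular projective curve that maps birationally, hence isomorphically, to the projective line over $\bk(\proj^{n-1})$.
The pullback of $\Oo_{\proj^1}(1)$ has degree $1$ on it. Now apply Proposition \ref{order}(b).
\end{proof}

\begin{para} \label{proofA}
{\bf Proof of Theorem \ref{A}.}
Suppose that $(Y,y)$ is sandwiched, and let $h$ be an equation.
By Corollary \ref{ci}, the quadratic part of $h$ is $uv+q(z_1,\dots,z_{n-1})$ in suitable coordinates.
The formal Morse lemma with parameters $z_1,\dots,z_{n-1}$ puts $h$ in the form $uv-g(z_1,\dots,z_{n-1})$. So (a) implies (b).

Conversely, suppose that $uv-g(z)$ defines an isolated singularity.
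Then $g$ has an isolated critical point, so by finite determinacy \cite{Sam} we may assume that $g$ is a nonzero polynomial.
The hypersurface $uv=g(z)$ in $\aff^{n+1}$ is a variety, and $(u,z)$ maps it birationally to $\aff^n$. \hfill\qedsymbol
\end{para}

\begin{para} \label{proofB}
{\bf Proof of Theorem \ref{B}.}
Replace $Z$ by a projective closure of an affine neighborhood of the image of $y$, and apply Lemma \ref{compact}.
We may then assume that $Y$ is projective and smooth outside $y$.
The generic fiber does not contain $y$, so it is smooth and projective, and geometrically it is $\proj^1$.
Assertion (a) follows from Proposition \ref{order}(a).

In case (b) the generic fiber has a rational point, whose closure is a Weil divisor of degree $1$ on that fiber.
A complete intersection local ring of dimension at least $4$ with an isolated singularity is factorial \cite[XI, 3.14]{SGA}, so this divisor is Cartier.
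Proposition \ref{order}(b) and the Morse lemma show that $(Y,y)$ is of type $cA$. \hfill\qedsymbol
\end{para}

\section{Applications and examples}
\label{secapp}

The Gorenstein terminal singularities of complex threefolds are the isolated compound Du Val points \cite{Rei}.
They are hypersurface singularities, divided into the types $cA$, $cD$ and $cE$. So Theorem \ref{A} gives:

\begin{corollary}
A Gorenstein terminal singularity of a complex threefold is sandwiched if and only if it is of type $cA$.
In particular, a birational map from a threefold to a smooth threefold is undefined at every terminal point of type $cD$ or $cE$.
\end{corollary}

\begin{corollary}
Let $X$ be a smooth complex projective variety without rational curves, for instance an abelian variety.
If $Y$ is a projective variety with canonical singularities that is birational to $X$, then every isolated hypersurface singularity of $Y$ is of type $cA$.
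\end{corollary}

\begin{proof}
Choose a resolution $Y'\to Y$ on which the map to $X$ is a morphism.
The fibers of $Y'\to Y$ are rationally chain connected \cite{HM}, so they are mapped to points of $X$.
As $Y$ is normal, $Y\dashrightarrow X$ is a morphism, and Theorem \ref{A} applies.
\end{proof}

Theorem \ref{A} also has the following algebraic consequence.

\begin{corollary} \label{rings}
Let $n\ge2$, and let $B$ be a finitely generated $\bk$-algebra with $\bk[t_1,\dots,t_n]\subseteq B\subseteq\bk(t_1,\dots,t_n)$, where the $t_i$ are indeterminates.
Then every isolated hypersurface singularity of $\Spec B$ is of type $cA$.
\end{corollary}

This covers all finitely generated cluster algebras and upper cluster algebras, since they contain the variables of an initial seed.
The singularities of cluster algebras of finite type with trivial coefficients were computed in \cite{BFMS}.

\begin{example}
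Let $\bk$ be algebraically closed, let $n\ge2$ and $a_0,\dots,a_n\ge2$, and let $B=\bk[z_0,\dots,z_n]/(z_0^{a_0}+\dots+z_n^{a_n})$.
Then $\Frac B$ is generated over $\bk$ by $n$ elements of $B$ if and only if at least two of the $a_i$ are equal to $2$.
Necessity follows from Corollary \ref{rings}, and sufficiency from writing a sum of two squares as $uv$.

Irrationality does not explain this. For $z_0^2+z_1^3+z_2^3+z_3^3$, which defines a terminal point of type $cD$,
the field $\Frac B$ is generated by the three fractions $z_0/z_1$, $z_2/z_1$ and $z_3/z_1$.
\end{example}

\begin{example} \label{sharp}
For $n\ge3$, the cubic cone
$$
z_1u^2+z_2v^2+z_1^3+\dots+z_{n-1}^3=0
$$
in $\aff^{n+1}$ has an isolated singularity of multiplicity $3$.
The generic fiber of its projection to $\Spec\bk[z_1,\dots,z_{n-1}]$ is a smooth affine conic.
So the bound in Theorem \ref{B}(a) is sharp, and pure transcendence cannot be omitted from Theorem \ref{B}(b).
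\end{example}

\begin{example} \label{noniso}
For $j\ge3$, the normal hypersurface $u_1\cdots u_j=v_1\cdots v_j$ has multiplicity $j$ at the origin, and forgetting $v_j$ maps it birationally to $\aff^{2j-1}$.
So the singularity must be assumed isolated in Theorems \ref{A} and \ref{B}.
\end{example}

\end{document}
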